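\documentclass{amsart}
\usepackage{amssymb,amscd}
\usepackage[margin=1.2in]{geometry}

\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bk}{\Bbbk}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\LQ}{\mathcal LQ}
\newcommand{\TQ}{T^*Q}
\newcommand{\hh}{\mathbf h}
\newcommand{\ro}{\mathrm o}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\CO}{\mathcal{CO}}
\newcommand{\OC}{\mathcal{OC}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
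\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Viterbo's theorem for framed $E_2$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

In \cite{Vi}, Viterbo related the symplectic cohomology of the cotangent bundle of a closed manifold $Q$ to the homology of the free loop space $\LQ$; other proofs followed in \cite{AS1,SW}. Kragh \cite{Kr} found that a twist is needed over the integers. The definitive homological statement is Abouzaid's \cite{Ab}: for every closed $Q$ there are a local system $\eta$ on $\LQ$ and an isomorphism of Batalin--Vilkovisky ($BV$) algebras
\[
 SH^*(\TQ;\bZ)\cong H_{-*}(\LQ;\eta).
\]

Both sides are the homology of richer objects. The $BV$ operad is the homology of the operad of framed little discs, or framed $E_2$ operad. Abouzaid, Groman and Varolgunes \cite{AGV} made this operad act on Floer cochains, and Brav and Rozenblyum \cite{BR} made it act on the chains of the free loop space. Such an action contains an $A_\infty$ product, an $L_\infty$ bracket, a chain-level circle action, power operations in positive characteristic, and all the homotopies relating them. The $BV$ algebra does not record this information. We prove that the Floer-theoretic and the topological actions agree.

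\begin{mainthm}\label{thm:main}
Let $Q$ be a closed connected manifold, $\bk$ a commutative ring, and $\tau\in H^2(Q;\bk^\times)$. The count of half-cylinders with boundary on moving cotangent fibres extends to an equivalence of framed $E_2$-algebras
\[
 \cF\colon C_{*}(\LQ;\eta)\xrightarrow{\ \simeq\ } SC^*(\TQ;\tau).
\]
\end{mainthm}

The target is the complex of symplectic cochains twisted by $\tau$, with the operations that count genus $0$ curves (Definition \ref{def:SC}). The source carries the string topology structure that the construction of \cite{BR} assigns to the twisted chains on the based loop space (Definition \ref{def:string}). Here $\eta$ is Abouzaid's local system, tensored with the transgression of $\tau$. If $Q$ is oriented and $\tau=w_2(Q)$, the twists cancel and the source is the algebra of \cite{BR} itself. We make no assumption on orientability, spin structures, the fundamental group, or the characteristic.

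The source is built from homotopy-theoretic data, which has the following consequence.

\begin{maincor}\label{cor:main}
If $g\colon Q\to Q'$ is a homotopy equivalence of closed connected manifolds and $\tau\in H^2(Q';\bk^\times)$, the framed $E_2$-algebras $SC^*(\TQ;g^*\tau)$ and $SC^*(\TQ';\tau)$ are equivalent.
\end{maincor}

Thus this structure distinguishes neither the cotangent bundles of exotic spheres, nor those of the lens spaces $L(7,1)$ and $L(7,2)$.

We do not match the higher operations one at a time. By \cite{BR}, a framed $E_2$-algebra is determined by an $E_2$-algebra, a circle-equivariant module, and an invariant vector. One Floer-theoretic construction compares all three:
\[
\parbox{32em}{allow the boundary condition to move through the family of cotangent fibres, and pay for the length of its path with the slope of the Hamiltonian.}
\]
Universal properties then produce the comparison maps with all their coherences. What remains is to show that two maps induce isomorphisms on homology, and to compute the image of the constant loops.

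The result is limited in two respects.
\begin{enumerate}
\item It concerns surfaces of genus $0$ with one output. We do not prove the analogue for arbitrary genus and several outputs.
\item It concerns chain complexes. We do not prove the analogue for ring spectra.
\end{enumerate}

Section \ref{sec:top} is topological, and defines the string topology algebra. Section \ref{sec:floer} constructs the Floer operations. The two computations are in Section \ref{sec:iso}, and the proofs of the main results in Section \ref{sec:proof}. Section \ref{sec:lit} discusses earlier work and the origin of the ideas that we use.

\section{String topology using based loops}\label{sec:top}

\subsection{Conventions}
Let $n=\dim Q\geq1$. Fix a metric, a base point $q_*$, an orthonormal frame of $T^*_{q_*}Q$, and a pointed map $Q\to K(\bk^\times,2)$ representing $\tau$.

A \emph{complex} is a $\bZ$-graded $\bk$-module with a second grading by $\bZ/2$, called parity, and an odd differential of degree $1$. Koszul signs are computed from the parity. Ordinary complexes are those whose parity is the degree modulo $2$, and no others occur when $Q$ is orientable. In general this convention accounts for the twisted signs of \cite[Section 2.1]{Ab}. The shift $[n]$ changes both degree and parity. A \emph{line} is a free module of rank $1$ in a single degree and parity. We write $\cD$ for the derived $\infty$-category of complexes, which is presentably symmetric monoidal.

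The symbol $C_*$ denotes unnormalised singular chains, placed in non-positive degrees and equipped with the shuffle product. An algebra over the chains of a topological operad, with cofibrant underlying complexes, defines an algebra in $\cD$ over that operad. We use this tacitly; all the complexes below are cofibrant. Framed $E_2$-algebras and their equivalences are understood in $\cD$.

\subsection{Surfaces with labelled boundary}
Consider three model surfaces, indexed by \emph{colours} $c$, $o$ and $m$:
\[
 U_c=\bC,\qquad U_o=\{\operatorname{Im}z\geq0\},\qquad U_m=\{|z|\geq1/2\}.
\]
We use coordinates $z=e^{-2\pi(s+it)}$ on $U_c$ and $U_m$, and $z=-e^{-\pi(s+it)}$ on $U_o$. The \emph{core} of a model is the subset $|z|\leq1$.

An \emph{operation} with inputs $\kappa_1,\dots,\kappa_r$ ($r\geq0$) and output $\kappa$ is either the identity of a core, or an orientation-preserving embedding $\theta$ of the disjoint union of the cores of the $U_{\kappa_i}$ into $U_\kappa\cap\{|z|<1\}$. We require that $\theta$ take a point to $\partial U_\kappa$ exactly when the point lies on some $\partial U_{\kappa_i}$. On an input of colour $m$, we require that $\theta$ agree with a rotation to infinite order along $|z|=1/2$.

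With the $C^\infty$ topology, operations form a coloured operad $\cO$. It is weakly equivalent to the operad of oriented embeddings among the surfaces $\bR^2$, $\bR\times[0,\infty)$ and $S^1\times[0,\infty)$. Its part of colour $c$ is the framed $E_2$ operad. The symmetric groups act freely, since the images of the inputs are disjoint.

An operation has at most one input of colour $m$. If it has one, the output has colour $m$ and the other inputs have colour $c$. Extending the rotation over $|z|\leq1/2$ then turns it into an operation of colour $c$. We call this \emph{filling the hole}.

To an operation other than the identity we associate a surface $\Sigma$: fill the hole if there is an input of colour $m$, then remove the images of the origins of the inputs. The punctured cores are positive ends of $\Sigma$, and $|z|\geq1$ is a negative end. Let $\cO_\emptyset\subset\cO$ be the suboperad, on the colours $c$ and $m$, of operations with $\partial\Sigma=\emptyset$. Filling the hole is a map of operads from $\cO_\emptyset$ to the framed $E_2$ operad.

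A \emph{label} is a smooth map $\gamma\colon\partial\Sigma\to Q$ which equals $q_*$ on a neighbourhood of the ends. If the output has colour $o$, a label is a based loop. If the output has colour $m$ and $\partial\Sigma\neq\emptyset$, it is a free loop. Labelled operations form an operad $\cO_Q$, whose composition inserts the label of the inner operation. It contains $\cO$ as the operations with label $q_*$.

\subsection{Orientation lines}\label{sec:lines}
For a real Cauchy--Riemann operator $D$, let $|D|$ be the orientation line of its determinant, tensored with $\bk$, with the parity of the index. We recall linear gluing theory (\cite[Sections 1.4 and 4.2]{Ab}, \cite[Section 8.1]{FOOO}, \cite[Section 11]{Se}). Gluing along an end gives $|D\#D'|\cong|D|\otimes|D'|$. Gluing at an interior node, or at a boundary node, gives the same formula with an extra factor $|\bC^n|^{-1}$, or $|\bR^n|^{-1}$. These isomorphisms are associative and obey the Koszul rule. Operators on a sphere have a complex orientation. Consequently $|D|$ is canonically independent of how the complex bundle is extended over a disc. Indeed, the space of extensions has simply connected components because $\pi_2U(n)=0$, and the components are related by gluing spheres.

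For a loop $\gamma$, let $D_\gamma$ be an operator on the disc with boundary condition $\gamma^*\TQ$, for any extension of the complexification of this bundle. Its index is $n+w_1(\gamma)$ modulo $2$. The class $\tau$ transgresses to an even line $\tau_\gamma$, which is multiplicative under concatenation and trivial on constant loops. A map from an oriented surface to $Q$ trivialises the product of these lines over its boundary loops. Define lines of degree $n$ on free loops, and of degree $0$ on based loops, by
\[
 \eta_\gamma=|D_\gamma|^{-1}\otimes|\bC^n|\otimes\tau_\gamma,\qquad
 \nu_\gamma=|D_\gamma|^{-1}\otimes|\bR^n|\otimes\tau_\gamma .
\]
For trivial $\tau$, the computation of determinant lines in \cite[Section 4.2]{Ab} identifies $\eta$ with the local system of that name. It is invariant under rotation of loops. On a constant loop $D_\gamma$ is surjective with kernel $T_q^*Q$, so $\eta|Q$ is the orientation system, placed in degree $n$.

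Extend $\nu$ to a local system on $\cO_Q$. It is trivial if $\partial\Sigma=\emptyset$. Otherwise it is $\nu_\gamma$ or $\eta_\gamma[n]$, according as the output has colour $o$ or $m$. Under a composition of colour $o$, the disc of the new label is obtained by gluing the discs of the two old labels at a boundary node, where both equal $q_*$. A composition of colour $m$ only rotates the label. Hence $\nu$ is multiplicative, and
\[
 \cC=C_*(\cO_Q;\nu)
\]
is a differential graded operad. Since $\nu$ is multiplicatively trivial on the label $q_*$, the operad $\cC$ contains $C_*\cO$.

The operations without inputs form the initial $\cC$-algebra $T$, with
\begin{equation}\label{eq:T}
 T(c)\simeq\bk,\qquad A:=T(o)\simeq C_*(\Omega Q;\nu),\qquad T(m)\simeq C_*(\LQ;\eta)[n].
\end{equation}
The product on $A$ is concatenation, and $\cO(m;m)\simeq S^1$ acts on $T(m)$ by rotation.

\subsection{Framed $E_2$-algebras and Hochschild invariants}
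We write $\HH^*$ and $\HH_*$ for the Hochschild cochain and chain complexes. The functor $\HH_*=\int_{S^1}$ is symmetric monoidal, from associative algebras to complexes with a circle action. Thus $\HH_*(R)$ is a circle-equivariant algebra for every $E_2$-algebra $R$.

A \emph{calculus} is an $E_2$-algebra $R$ with an equivariant $\HH_*(R)$-module $M$. It is \emph{pointed} if a vector $v\in M^{hS^1}$ is given. It is then \emph{non-degenerate} if the composite $R\to\HH_*(R)\to M$, given by acting on $v$, is an equivalence.

Calculi arise in two ways. First, for an associative algebra $B$, the $E_2$-algebra $\HH^*(B)$ is final among those that act on $B$ in the category of associative algebras \cite[Section 5.3.1]{HA}. Applying $\HH_*$ to this action gives the \emph{standard calculus} $(\HH^*(B),\HH_*(B))$ of \cite[Section 2]{BR}. On homology, the action is the cap product.

Second, an $\cO_\emptyset$-algebra $(F,M)$ gives a calculus, functorially. Adjoin the annulus $S^1\times\bR$ as a further colour, by left Kan extension; its value is $\int_{S^1\times\bR}F=\HH_*(F)$. The products with $S^1$ of embeddings of intervals into $\bR$ and $[0,\infty)$ commute with rotations, and make $M$ an equivariant $\HH_*(F)$-module. In particular, by filling the hole, a framed $E_2$-algebra $F$ gives a pointed calculus $(F,F,1)$.

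\begin{thm}[Brav--Rozenblyum {\cite[Theorem 1.0.3]{BR}}]\label{thm:BR}
The assignment $F\mapsto(F,F,1)$ is an equivalence from framed $E_2$-algebras to non-degenerate pointed calculi, in any presentably symmetric monoidal $\infty$-category. \qed
\end{thm}

The operad $\cO$ links the two constructions, following an idea of Horel \cite{Ho}.

\begin{lem}\label{lem:formal}
Let $Y$ be an $\cO$-algebra in $\cD$, with values $F$, $B$, $M$ at $c$, $o$, $m$. There is a map of $E_2$-algebras $\CO\colon F\to\HH^*(B)$. If we restrict the standard calculus along it, there is a map of equivariant $\HH_*(F)$-modules
\[
 \OC\colon\HH_*(B)\to M,
\]
which is natural in $Y$.
\end{lem}

\begin{proof}
The restriction of $Y$ to $c$ and $o$ defines factorization homology $\int$ on oriented surfaces with boundary, by left Kan extension. This functor is symmetric monoidal and satisfies excision \cite[Section 2]{AFT}. Consider $\int_{N\times I}$, where $N$ is an oriented $1$-manifold without boundary and $I$ is a union of copies of $\bR$ and $[0,\infty)$. For $N=\bR$, this is an action of $F$ on $B$ in associative algebras, and $\CO$ is its classifying map. By excision in $N$, the value at $N=S^1$, with its rotations, is obtained by applying $\HH_*$ to this action. So the calculus of the $\cO_\emptyset$-algebra $(F,\int_{U_m})$ is the restriction of the standard calculus along $\CO$.

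The counit of the Kan extension is a natural map of $\cO$-algebras $\int\to Y$ which is the identity at $c$ and $o$. Let $\OC$ be its component at $m$. Restricting the counit to $\cO_\emptyset$ shows that $\OC$ is a map of equivariant modules.
\end{proof}

\subsection{The string topology algebra}

\begin{lem}\label{lem:goodwillie}
For $Y=T$, the map $\OC\colon\HH_*(A)\to C_*(\LQ;\eta)[n]$ is an equivalence.
\end{lem}

\begin{proof}
The source is the colimit, over configurations of discs and half-discs in $U_m$, of the twisted chains on the space of loops that equal $q_*$ outside the half-discs. The colimit of these spaces is $\int_{S^1}\Omega Q$. It maps by an equivalence to $\LQ$, by non-abelian Poincar\'e duality for the connected space $Q$ \cite[Theorem 5.5.6.6]{HA}. The coefficients are all pulled back from $\eta[n]$, and twisted chains preserve colimits of spaces over $\LQ$.
\end{proof}

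\begin{lem}\label{lem:free}
The homology of $\HH_*(A)[-n]$ is free of rank $1$ over that of $\HH^*(A)$.
\end{lem}

\begin{proof}
The delooping of $\nu$ is a local system $\xi$ on $Q$ of $\cD$-linear categories, each equivalent to $\cD$. Its monodromy along $\gamma$ is the tensor product with $\nu_\gamma$. As $A$ is the Thom algebra of $\nu$, the category of $A$-modules is $\colim_Q\xi$ \cite[Section 7]{CCRY}. Let $i_q$ be the functor from $\xi_q$ to this colimit. The colimit is also the limit along the right adjoints $r_q$, so the $r_q$ are linear and continuous, and $\id\simeq\colim_q i_qr_q$.

Regard a bimodule $P$ as an endofunctor. Then $r_qPi_q$ is the tensor product with a complex $P_q$, and these complexes form a local system on $Q$. Adjunction and cyclicity of the trace give
\begin{align*}
 \HH^*(A,P)&=\Hom(\id,P)\simeq\lim_q\Hom(\id_{\xi_q},r_qPi_q)=\lim_qP_q,\\
 \HH_*(A,P)&=\tr(P)\simeq\colim_q\tr(r_qPi_q)=\colim_qP_q\otimes\tr(\id_{\xi_q}).
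\end{align*}
The line $\tr(\id_{\xi_q})$ has monodromy $\dim\nu_\gamma=(-1)^{w_1(\gamma)}$, so it is the orientation system. Poincar\'e duality now gives $\HH^*(A,P)\simeq\HH_*(A,P)[-n]$, naturally in $P$. Take $P=A$. Naturality under the endomorphisms of this bimodule says that the resulting isomorphism is linear over the homology of $\HH^*(A)$.
\end{proof}

If a complex $M$ with a circle action has no cohomology in negative degrees, the homotopy fixed point spectral sequence gives
\begin{equation}\label{eq:rigid}
 H^0(M^{hS^1})=H^0(M).
\end{equation}
This applies to the chains $C_*(Q;\eta)$ on the constant loops, for which $H^0\cong\bk$. A generator therefore has a unique invariant lift. We write $[Q]$ for its image in $C_*(\LQ;\eta)^{hS^1}$, and call it a \emph{fundamental class}.

\begin{defin}\label{def:string}
The \emph{string topology algebra} is the framed $E_2$-algebra that corresponds, under Theorem \ref{thm:BR} and Lemma \ref{lem:goodwillie}, to the pointed calculus
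\begin{equation}\label{eq:stringcalc}
 \big(\HH^*(A),\ \HH_*(A)[-n],\ [Q]\big).
\end{equation}
Its underlying complex, with the circle action, is $C_*(\LQ;\eta)$.
\end{defin}

Non-degeneracy of \eqref{eq:stringcalc} is known when $\xi$ is trivial \cite{BD}; we verify it in general in Section \ref{sec:proof}. Two fundamental classes differ by a unit of $\bk$, and multiplying the module by this unit identifies the two pointed calculi. The class for which $\cF$ is unital is fixed in Proposition \ref{prop:unit}.

\begin{rem}\label{rem:xi}
For $\bk=\bZ$ and trivial $\tau$, the definition of $\nu$ makes sense for any rank $n$ vector bundle over a pointed space. So $\xi$ is pulled back from $BO(n)$. The classifying space of $\bZ$-lines of degree $0$ is $K(\bZ/2,1)\times K(\bZ/2,2)$, hence $\xi$ is classified by universal polynomials in $w_1$ and $w_2$. On oriented bundles, $\nu$ is the line of spin structures \cite[Section 4.2]{Ab}, so $\xi$ is classified by $w_2$. This is why the twists cancel when $Q$ is oriented and $\tau=w_2(Q)$.
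\end{rem}

\section{Operations with moving boundary conditions}\label{sec:floer}

In this section we construct a $\cC$-algebra from Floer theory. Only moduli spaces of dimension at most $1$ occur, and we use the usual Fredholm, compactness and gluing theory for exact manifolds (\cite[Chapters 1 and 2]{Ab}, \cite[Sections 8--12]{Se}). A moving cotangent fibre can locally be made constant by the lift of a domain-dependent diffeomorphism of $Q$, so the local analysis is the same as for a fixed Lagrangian.

\subsection{Floer data}
Let $\lambda=p\,dq$, $\omega=d\lambda$, $\rho=|p|$, and $\omega(X_H,\cdot)=-dH$. Almost complex structures are compatible with $\omega$, and satisfy $d\rho\circ J=-\lambda$ outside a compact set. A Hamiltonian $H_t$ has \emph{slope} $b>0$ if $H_t-b\rho$ is constant outside a compact set.

A \emph{Floer colour} is a triple $\hh=(\kappa,H_t,J_t)$, where $t\in S^1$ if $\kappa\in\{c,m\}$, and $t\in[0,1]$ if $\kappa=o$. By an \emph{orbit} we mean a $1$-periodic orbit in the first case, and a time-$1$ chord from $T^*_{q_*}Q$ to itself in the second. We require that $H$ have a slope which is not the length of a closed geodesic, respectively of a geodesic loop at $q_*$. We also require that the orbits be non-degenerate and the Floer trajectories regular. The action of an orbit is $\cA(x)=\int x^*\lambda-H\,dt$, which is the negative of the one in \cite{Ab}.

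\begin{defin}
Take a labelled operation other than the identity, and a Floer colour of the appropriate type at each end. A \emph{Floer datum} consists of a complex structure $j$ on the oriented surface $\Sigma$, almost complex structures $J_z$ for $z\in\Sigma$, and a $1$-form $K$ on $\Sigma$ with values in $C^\infty(\TQ)$, subject to two conditions.
\begin{enumerate}
\item On each end, $j$ is standard, $J_z=J_t$ and $K=H_t\,dt$.
\item Outside a compact subset of $\TQ$, we have $K=\rho\beta+\beta'$ for real $1$-forms $\beta,\beta'$ on $\Sigma$ with
\begin{equation}\label{eq:beta}
 d\beta\leq0,\qquad \beta(v)\geq|d\gamma(v)|\quad\text{for $v$ positively tangent to $\partial\Sigma$.}
\end{equation}
\end{enumerate}
\end{defin}

Floer data compose, by replacing the datum on a positive end with the datum on the core of another operation. The result is smooth, because both data agree to infinite order with the standard one along the cut. Smooth families over simplices therefore form a simplicial operad $\cP$, to which we adjoin identities formally. In a family we ask that the compact subsets of $\TQ$, and the neighbourhoods on which the label equals $q_*$, can be chosen uniformly. There is a forgetful map $\pi$ from $\cP$ to the singular complex of $\cO_Q$.

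\begin{lem}\label{lem:lift}
Fix input colours of slopes $b_1,\dots,b_r$, and a compact smooth family of labelled operations. The family lifts to $\cP$ for every output colour of sufficiently large slope $b_0$. If the labels are constant or absent, $b_0>\sum b_i$ suffices. Any two lifts with the same colours are homotopic through lifts.
\end{lem}

\begin{proof}
The choices of $j$ and $J$ are contractible, and the conditions on $K$ are convex. This proves the last claim, and reduces the others to finding $\beta$ locally in the parameter. Choose a $1$-form $\beta_\partial$ on $\partial\Sigma$ which vanishes near the ends and dominates $|d\gamma|$; take $\beta_\partial=0$ for constant labels. Suppose that $\sum b_i-b_0+\int\beta_\partial$ is negative, and choose a non-positive $2$-form with this integral, supported away from the ends and the boundary. By the relative de Rham theorem, it has a primitive $\beta$ which restricts to $\beta_\partial$ on the boundary and to $b_i\,dt$ on the $i$th end.
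\end{proof}

\subsection{Compactness}
Given a Floer datum, we study maps $u\colon\Sigma\to\TQ$ with
\begin{equation}\label{eq:floer}
 (du-X_K)^{0,1}=0,\qquad u(z)\in T^*_{\gamma(z)}Q\quad\text{for }z\in\partial\Sigma,
\end{equation}
which converge to orbits $x_1,\dots,x_r$ at the inputs and $x_0$ at the output. Their energy is
\begin{equation}\label{eq:energy}
 E(u)=\frac12\int_\Sigma|du-X_K|^2=\sum_{i\geq1}\cA(x_i)-\cA(x_0)+\int_{\partial\Sigma}(u^*\lambda-u^*K)+\int_\Sigma u^*R_K .
\end{equation}
Here $R_K$ is the curvature of $K$. It vanishes on the ends, and equals $\partial_sH\,ds\wedge dt$ when $K=H_{s,t}\,dt$.

\begin{lem}\label{lem:compact}
Let $R$ be such that $J$ and $K$ have the prescribed form on $\{\rho\geq R\}$, and all the orbits lie in $\{\rho<R\}$. Then every solution lies in $\{\rho\leq R\}$.
\end{lem}

\begin{proof}
Otherwise, choose a regular value $R'>R$ of $\rho\circ u$ and of its restriction to $\partial\Sigma$, with $\Sigma'=\{\rho\circ u\geq R'\}$ non-empty. This is a compact surface with corners. The energy of $u|\Sigma'$ is positive, since $\rho\circ u$ is not locally constant and $d\rho(X_K)=0$. Since $d\beta\leq0$, Stokes's theorem gives
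\[
 0<E(u|\Sigma')=\int_{\Sigma'}u^*\omega-d(\rho\circ u)\wedge\beta\leq\int_{\partial\Sigma'}u^*\lambda-(\rho\circ u)\beta .
\]
Let $v$ be positively tangent to $\partial\Sigma'$. Along $\partial\Sigma$, the integrand takes the value $\langle p,d\gamma(v)\rangle-|p|\beta(v)$ on $v$, which is non-positive by \eqref{eq:beta}. Along $\rho\circ u=R'$, its value is
\[
 \lambda\big((du-X_K)v\big)=-\lambda\circ J\big((du-X_K)jv\big)=-d(\rho\circ u)(jv),
\]
which is non-positive because $jv$ points into $\Sigma'$. This is a contradiction.
\end{proof}

The two integrands in \eqref{eq:energy} vanish on the ends, so the lemma also bounds the energy, uniformly in compact families. The bound is unchanged if we insert translation-invariant necks. Exactness excludes spheres, and discs with boundary on a fibre. Thus solutions degenerate only by breaking along ends and necks.

\subsection{Orientations}
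For a periodic orbit $x$, let $D_x$ be the usual operator on the plane with a negative end. For a chord $x$, choose a unitary trivialisation of $x^*T\TQ$ which at both endpoints comes from the fixed frame. Let $D_x$ be the resulting operator on the half-plane, with a negative end and boundary condition $\bR^n$. By Section \ref{sec:lines}, $|D_x|$ does not depend on the trivialisation. Put $\ro_x=|D_x|\otimes\tau_x$, where $\tau_x$ refers to the projection of $x$ to $Q$.

We place $\ro_x$ in the degree $\deg x$ determined by the vertical distribution, as in \cite[Sections 1.4 and 5.2]{Ab}. All our boundary conditions are vertical, so the linearisation $D_u$ of \eqref{eq:floer} has index
\begin{equation}\label{eq:index}
 \ind D_u=\deg x_0-\sum_{i\geq1}\deg x_i-n\varepsilon .
\end{equation}
Here $\varepsilon=1$ if the output has colour $m$ and $\partial\Sigma\neq\emptyset$, and $\varepsilon=0$ otherwise. Let $CF(\hh)$ be the Floer complex $\bigoplus\ro_x$, shifted by $[n]$ if $\hh$ has colour $m$.

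\begin{lem}\label{lem:orient}
With this shift understood, there are canonical isomorphisms
\[
 |D_u|\otimes\nu\otimes\ro_{x_1}\otimes\dots\otimes\ro_{x_r}\cong\ro_{x_0},
\]
where $\nu$ is the line of the labelled operation. They are compatible with permutations, with gluing, and with filling the hole.
\end{lem}

\begin{proof}
Glue the operators $D_{x_i}$ to the inputs of $D_u$. The result is an operator on a model surface, asymptotic to $x_0$. If there is a boundary, the frame identifies the boundary condition with $\gamma^*\TQ$. Pinch the surface along $|z|=1$. One component carries $D_{x_0}$. The other is a sphere if $\partial\Sigma=\emptyset$. Otherwise it carries $D_\gamma$, attached at a boundary node for the output $o$, and at an interior node for the output $m$. In each case the second component and the node together contribute the inverse of the index-theoretic factor of $\nu$. The projection of $u$ to $Q$ supplies the isomorphism for the factors $\tau$.

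For a glued map, cap all the inputs, and pinch along both the output curve and the gluing curve. Performing the pinchings in one order gives the composite of the two isomorphisms. The other order gives the isomorphism for the glued map, combined with the multiplication of $\nu$. They agree by associativity of linear gluing. The other two compatibilities hold by construction.
\end{proof}

\subsection{Counting solutions}
Counts of curves respect composition only up to homotopy, so we use the Boardman--Vogt resolution \cite{BV}. Consider a rooted tree whose vertices $v$ carry simplices of $\cP$ other than identities, of dimensions $d_v$, with matching colours along the set $E$ of internal edges. Its \emph{cell} is
\[
 \Box=\prod_v\Delta^{d_v}\times[0,\infty]^{E}.
\]
A point of $\Box$ determines a possibly broken surface with a Floer datum: compose the data, inserting at each edge a translation-invariant neck of the given length. A cell has three kinds of faces. A face of a simplex gives another cell. A face where an edge has infinite length is a product of two cells. A face where an edge has length $0$ is a union of cells of the contracted tree, by the shuffle triangulation of the product of two simplices.

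Let $W$ be the free graded operad on the oriented cells, with coefficients in $\nu$, and with the oriented boundary as differential. There is a map of operads $W\to C_*(\cP;\nu)$ which is the identity on trees with one vertex, and kills the other cells. It is a quasi-isomorphism. To see this, filter $W$ by the number of vertices. In the associated graded complex, each internal edge contributes an acyclic tensor factor, spanned by $[0,\infty]$ and $\{\infty\}$. So the inclusion of the trees without internal edges, which is a section, is a quasi-isomorphism.

\begin{prop}\label{prop:count}
Counting rigid solutions makes the complexes $CF(\hh)$ an algebra over $W$. A cell with a leaf of colour $m$ acts in the same way as the cell obtained by filling the hole.
\end{prop}

\begin{proof}
Over each cell we add to $K$ a perturbation which vanishes on the ends and outside a compact subset of $\TQ$. This does not affect \eqref{eq:beta}. The perturbation is continuous in the parameter, and smooth on the pieces of a finite polyhedral subdivision of the cell. We require the following.
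\begin{enumerate}
\item On each face it agrees with the choices for that face.
\item When an edge is sufficiently long, it vanishes on that neck, and is given on the two sides by the choices for the two subtrees.
\item Over each open piece of the subdivision, the moduli spaces of virtual dimension at most $1$ are regular.
\end{enumerate}
We treat the trees of colour $c$ first, and pull these choices back to the trees with a leaf of colour $m$. We then treat the remaining trees. In both stages we argue by induction on the dimension of the cell. The symmetric groups act freely on $\cP$, so decorated trees have no automorphisms, and we make one choice in each orbit of cells.

Conditions (1) and (2) prescribe the perturbation on the boundary and near the faces at infinity, consistently by induction. Condition (3) holds on this region if the threshold in (2) is large enough. Indeed, a limit of the solutions in question, as an edge becomes infinite, is a broken solution of virtual dimension at most $0$. By induction its components are rigid and regular, and the gluing theorem shows that nearby solutions are regular.

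Perturbations form a vector space, so the prescribed one extends over the cell. Choose $R$ as in Lemma \ref{lem:compact} for this extension, and vary the extension by small terms supported in $\{\rho\leq R+1\}$, away from the prescribed region. By compactness, all solutions remain in $\{\rho<R+1\}$. At a point of the domain outside the ends and necks, such variations change $(X_K)^{0,1}$ by an arbitrary vector. An element of the cokernel of the universal linearised operator therefore vanishes on an open set, and hence everywhere by unique continuation. The Sard--Smale theorem gives (3).

A rigid solution over an oriented cell trivialises $|D_u|$. Lemma \ref{lem:orient} then gives a map $\nu\otimes\bigotimes\ro_{x_i}\to\ro_{x_0}$, which has degree $-\dim\Box$ by \eqref{eq:index}. The cell acts by the sum of these maps. The boundary of a $1$-dimensional moduli space consists of solutions from which a Floer trajectory has broken off, and of rigid solutions over the faces of the cell; interior walls of the subdivision contribute twice with opposite signs. Over a face at infinity, Lemma \ref{lem:orient} identifies the count with the composite of the two actions. So the commutator of the differential with the action of $\Box$ is the action of $\partial\Box$.
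\end{proof}

\subsection{Passing to the limit}
As in \cite{AGV}, we remove the dependence on Floer data by a two-sided bar construction. Let
\[
 Z(\kappa)=B\big(\cC(\pi-;\kappa),\,W,\,CF\big)
\]
be the total complex of the simplicial object $k\mapsto\cC(\pi-;\kappa)\circ W^{\circ k}\circ CF$, where $\circ$ is the composition product. Composition on the left makes $Z$ a $\cC$-algebra. In particular, there is a unique map of $\cC$-algebras $T\to Z$.

\begin{prop}\label{prop:limit}
\begin{enumerate}
\item If the slopes of Floer colours $\hh_1,\hh_2,\dots$ of type $\kappa$ increase to infinity, then $H^*Z(\kappa)=\colim_kH^*CF(\hh_k)$, along continuation maps.
\item If a cycle in $T(\kappa)$ lifts to a cycle of Floer data, its image in $H^*Z(\kappa)$ is the count of solutions for those data.
\item The restriction of $Z$ to $\cO_\emptyset$ is equivalent to $(Z(c),Z(c)[n])$, with the action given by filling the hole.
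\end{enumerate}
\end{prop}

\begin{proof}
(1) Choose continuation data from $\hh_k$ to $\hh_{k+1}$, and paths from their underlying embeddings to the identity. These give a map of right $W$-modules from the mapping telescope of the $W(-;\hh_k)$ to $\cC(\pi-;\kappa)$. Apply Lemma \ref{lem:lift} to families over spheres and discs, after smoothing them. It shows that the spaces of Floer data converge, as $k\to\infty$, to the weak homotopy type of the spaces of labelled operations. So the map from the telescope is a quasi-isomorphism.

In each arity, both sides are complexes of free modules over the symmetric group, in non-positive degrees. The map is therefore an equivariant chain homotopy equivalence, and induces a quasi-isomorphism of bar constructions. Finally, the bar construction commutes with telescopes, and $B(W(-;\hh),W,CF)\simeq CF(\hh)$ by the extra degeneracy.

(2) Let $W_0$ be the $W$-algebra of operations without inputs, and let $T'$ be the bar construction with $W_0$ in place of $CF$. The count $W_0\to CF$ gives a map of $\cC$-algebras $T'\to Z$. By the argument for (1), the augmentation $T'\to T$ is a quasi-isomorphism. As $T$ is initial, the map $T\to T'$ is a section of the augmentation, and its composite with $T'\to Z$ is the given map.

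(3) Let $Z_\emptyset$ be the bar construction formed using only operations in $\cO_\emptyset$. Then $Z_\emptyset(c)=Z(c)$, and each summand of $Z_\emptyset(m)$ has exactly one leaf of colour $m$. Inclusion and filling the hole give maps of modules
\[
 Z(m)\longleftarrow Z_\emptyset(m)\longrightarrow Z(c)[n],
\]
the second by Proposition \ref{prop:count}. The argument for (1) shows that both are quasi-isomorphisms.
\end{proof}

\begin{defin}\label{def:SC}
The \emph{symplectic cochains} $SC^*(\TQ;\tau)$ are the framed $E_2$-algebra $Z(c)$. The \emph{wrapped cochains} of the fibre are the associative algebra $CW^*=Z(o)$.
\end{defin}

The definition of $Z(c)$ involves only punctured spheres, with no reference to Lagrangians or labels. Its cohomology is symplectic cohomology, with the unit, product and $BV$ operator given by the counts of \cite[Chapter 2]{Ab}. We abbreviate it to $SC^*$.

\section{From loop spaces to Floer cohomology}\label{sec:iso}

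By \eqref{eq:T} and Proposition \ref{prop:limit}(3), the map $T\to Z$ has components
\[
 \Phi\colon A\to CW^*,\qquad \cF\colon C_*(\LQ;\eta)\to SC^* .
\]
The first is a map of algebras, and the second is circle-equivariant. We study them by the energy argument of Abbondandolo and Schwarz \cite{AS1}.

\subsection{Stationary solutions}
We treat the two maps together. Let $\Lambda$ be the space of smooth free or based loops, with coefficients $\eta$ or $\nu$ understood. In the free case, let $\Sigma$ be the negative half-cylinder $U_m$. In the based case, let $\Sigma\subset\bR\times[0,1]$ be a negative half-strip whose corners are smoothly rounded, so that $dt\geq0$ on the oriented boundary. Take $K=H_t\,dt$ and $J=J_t$. A loop $\gamma\in\Lambda$ gives the label $(s,t)\mapsto\gamma(t)$, and \eqref{eq:beta} holds when its speed is at most the slope of $H$. By Proposition \ref{prop:limit}(2), these data compute $\cF$ and $\Phi$ on homology. Different perturbations give cobordant moduli spaces, so we may use perturbations as small as we like.

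For a potential $\phi_t\colon Q\to\bR$, put
\[
 L_t(q,v)=\tfrac12|v|^2-\phi_t(q),\qquad S(\gamma)=\int L_t(\gamma,\dot\gamma)\,dt,\qquad H^\infty=\tfrac12\rho^2+\phi_t .
\]
Critical points $\gamma$ of $S$ correspond to orbits $x$ of $H^\infty$, with $S(\gamma)=\cA(x)$. They are non-degenerate for generic $\phi$. By the index theorem, if $\gamma$ has Morse index $\mu$, then $\deg x=n-\mu$ in the free case and $\deg x=-\mu$ in the based case (\cite{Du,AS1}; see \cite{We} for genericity and for non-orientable loops). In both cases \eqref{eq:index} gives $\ind D_u=-\mu$ for solutions on $\Sigma$ with output $x$.

We say that $H$ \emph{dominates} a loop $\gamma$ if
\begin{equation}\label{eq:fenchel}
 \langle p,\dot\gamma(t)\rangle-H_t(\gamma(t),p)\leq L_t(\gamma(t),\dot\gamma(t))\quad\text{for all $t$ and $p$.}
\end{equation}
The speed of $\gamma$ is then at most the slope. For any map $u$ with boundary condition $\gamma$ which converges exponentially to $x$, Stokes's theorem gives
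\begin{equation}\label{eq:AS}
 \int_\Sigma\omega(\partial_su,\partial_tu-X_H)\,ds\,dt=\int_{\partial\Sigma}(u^*\lambda-H\,dt)-\cA(x)\leq S(\gamma)-\cA(x).
\end{equation}
For a solution the left-hand side is the energy, so $\cA(x)\leq S(\gamma)$.

\begin{lem}\label{lem:stationary}
Let $\gamma_0$ be a non-degenerate critical point of index $\mu$, and suppose that $H=H^\infty$ near the corresponding orbit $x_0$. Let $N$ be a compact $\mu$-dimensional manifold of loops dominated by $H$, containing $\gamma_0$ in its interior. Suppose that $\gamma_0$ is the unique maximum of $S|N$, and is non-degenerate as such. Then the only solution with label in $N$ and output of action at least $S(\gamma_0)$ is $u(s,t)=x_0(t)$. It is a rigid, regular point of the moduli space parametrised by $N$.
\end{lem}

\begin{proof}
By \eqref{eq:AS}, such a solution has label $\gamma_0$ and zero energy. It is thus independent of $s$, and is an orbit lying over $\gamma_0$. Equality holds in \eqref{eq:fenchel} along it. For the Hamiltonians used below, equality in \eqref{eq:fenchel} holds only when $p$ is dual to $\dot\gamma$, and we include this condition in the definition of domination. So the orbit is $x_0$.

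The parametrised linearised operator has index $0$, so it suffices to prove that it is injective. Let $(\zeta,Y)$ be in its kernel, with $\zeta\in T_{\gamma_0}N$. Choose loops $\gamma_\epsilon\in N$, and maps $u_\epsilon$ with boundary condition $\gamma_\epsilon$ converging exponentially to $x_0$, whose derivatives at $\epsilon=0$ are $\zeta$ and $Y$. The linearised equation gives
\[
 \partial_su_\epsilon=\epsilon\,\partial_sY+O(\epsilon^2),\qquad \partial_tu_\epsilon-X_H=\epsilon J\partial_sY+O(\epsilon^2).
\]
The second order term of \eqref{eq:AS} is therefore
\[
 \int_\Sigma|\partial_sY|^2\leq\tfrac12\operatorname{Hess}S(\zeta,\zeta).
\]
The Hessian is negative definite on $T_{\gamma_0}N$, so $\zeta=0$ and $\partial_sY=0$. As $Y$ decays, it vanishes.
\end{proof}

\subsection{The isomorphisms on homology}

\begin{prop}\label{prop:iso}
The maps $\Phi$ and $\cF$ are quasi-isomorphisms.
\end{prop}

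\begin{proof}
Fix a generic potential with $0<\phi\leq1$ and $|\nabla\phi|\leq1$. We first construct Hamiltonians $H_k$, $k\geq5$, with non-degenerate orbits, such that:
\begin{enumerate}
\item $H_k=H^\infty$ on $\{\rho\leq k\}$;
\item $H_k\leq H_{k+1}$, and the slopes increase to infinity;
\item $H_k$ dominates the loops of speed at most $k/2$;
\item orbits of $H_k$ that meet $\{\rho\geq k\}$ have action at least $k^2/2-Ck$, with $C$ independent of $k$.
\end{enumerate}
Let $h_k$ be a convex function which equals $\rho^2/2$ for $\rho\leq k+1$ and satisfies $h_k'<\rho$ beyond. We ask that it be linear for $\rho\geq k+2$, with a slope in $(k+1,k+2)$ that is not a geodesic length. Let $\chi$ be a decreasing cutoff function, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put $H_k=h_k(\rho)+\chi(\rho-k)\phi$. Then (1) and (2) hold, and the inequality in (2) is strict on $\{\rho\geq k+1\}$.

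On $\{\rho\leq k\}$, property (3) is the inequality $|p-v|^2\geq0$. For $\rho\geq k$ and $|v|\leq k/2$, we have
\[
 \langle p,v\rangle-H_k\leq k|v|-k^2/2\leq|v|^2/2-k^2/8<L-1 .
\]
Along the flow $|\dot\rho|\leq1$, so an orbit as in (4) lies in $\{\rho\geq k-1\}$. Its action is $\int(\rho\,\partial_\rho H_k-H_k)\,dt$, and $\rho h_k'-h_k\geq(k-1)^2/2$ in this region, which gives (4). Finally, we make these orbits non-degenerate by a small non-positive perturbation supported in $\{k\leq\rho\leq k+3\}$. This preserves (1)--(4).

Let $\Lambda^a=\{S<a\}$, and let $\Lambda_k^a$ be the subset of loops of speed at most $k/2$. We use only levels $a$ outside the countably many values of the action on orbits of $H^\infty$ and of the $H_k$. By \eqref{eq:AS}, and compactness, the count with sufficiently small perturbations gives maps
\begin{equation}\label{eq:window}
 H_*(\Lambda_k^{a'},\Lambda_k^a)\to HF_{(a,a')}(H_k)
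\end{equation}
to Floer cohomology in an action window. They are compatible with the long exact sequences of triples. They are also compatible with increasing $k$. Indeed, use continuation data with $\partial_sH\leq0$. Throughout the homotopy that glues them to $\Sigma$ and deforms the result to $H_{k+1}$, we can keep $\partial_sH\leq0$ and $H\geq H_k$. Then \eqref{eq:energy} and (3) still give $\cA(x)\leq S(\gamma)$.

In the limit over $k$ we obtain maps $H_*(\Lambda^{a'},\Lambda^a)\to\colim_kHF_{(a,a')}(H_k)$. We claim that they are isomorphisms. By (1) and (4), for large $k$ the generators in the window are the critical points of $S$ in the window. The functional $S$ is bounded below and satisfies the Palais--Smale condition on $W^{1,2}$ loops, and smooth loops have the same weak homotopy type in each open sublevel set. So both sides vanish if the window contains no critical value.

Consider next a narrow window around one critical value. For each critical point on that level, take a small disc of smooth loops tangent to the negative eigenspace of the Hessian. If the window is narrow enough, these discs represent a basis of $H_*(\Lambda^{a'},\Lambda^a)$. The Floer differential vanishes in the window, since all generators have the same action. For every large $k$, Lemma \ref{lem:stationary} shows that \eqref{eq:window} takes each disc to a generator of the corresponding line $\ro_x$. The map to the limit is therefore an isomorphism.

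The five lemma proves the claim for all windows. Take $a<\inf S$, let $a'\to\infty$, interchange the two direct limits, and apply Proposition \ref{prop:limit}(1).
\end{proof}

\subsection{Constant loops and the unit}
We need the image of $[Q]$ as a homotopy fixed point, which is more than its class in $SH^0$. We compute it at small slope, where there is no room for higher terms.

\begin{prop}\label{prop:unit}
There is a fundamental class with $\cF[Q]=1$ in $H^0\big((SC^*)^{hS^1}\big)$.
\end{prop}

\begin{proof}
Fix $\epsilon>0$ smaller than the length of every closed geodesic, and let $G=\cO(m;m)\simeq S^1$. Let $W_\epsilon\subset W$ be the differential graded category spanned by linear trees, all of whose edges have colour $m$ and slope less than $\epsilon$. Put
\[
 Z_\epsilon=B(C_*G,W_\epsilon,CF)[-n].
\]
This complex maps equivariantly to $Z_\emptyset(m)[-n]\simeq SC^*$. By Lemma \ref{lem:lift}, the proof of Proposition \ref{prop:limit}(1) applies with slopes increasing to $\epsilon$. So $H^*(Z_\epsilon)$ is the direct limit of the Floer groups of slopes $b<\epsilon$.

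Both invariant vectors come from $Z_\epsilon$. To see this for $\cF[Q]$, replace $CF$ by the $W_\epsilon$-module spanned by such linear trees, ending in a vertex without inputs whose label is a constant loop. Constant labels lift at every positive slope, so the resulting bar construction is equivalent to $C_*(Q;\eta)$. Counting maps it equivariantly to $Z_\epsilon$, compatibly with the map $T'(m)\to Z(m)$ in the proof of Proposition \ref{prop:limit}. For the unit, use instead the linear trees of colour $c$ and slopes less than $\epsilon$ that end in a vertex without inputs; $W_\epsilon$ acts on them by filling the hole. This gives a complex equivalent to $\bk$, with an equivariant map to $Z_\epsilon$ which lifts the unit.

We now compute. Given $b<\epsilon$, take $H=h(\rho)+\chi(\rho)\phi(q)$. Here $h$ is convex, equals $\rho^2/2$ near $0$, and has slope $b$ at infinity. The cutoff $\chi$ equals $1$ near $0$. The function $\phi$ is a sufficiently $C^2$-small Morse function with a single local minimum $q_0$. The orbits are then the critical points of $\phi$, graded by their Morse indices. So the Floer complex vanishes in negative degrees, and has the single generator $q_0$ in degree $0$.

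Since $H(q,p)\geq\phi(q)$, with equality only at $p=0$, this Hamiltonian dominates the constant loops, on which $S=-\phi$. Lemma \ref{lem:stationary}, with $N=Q$, shows that the count takes a fundamental class to a generator $g_b$ of $HF^0(H)\cong\bk$. These generators correspond under continuation maps. Hence $Z_\epsilon$ has no cohomology in negative degrees, and $H^0(Z_\epsilon)$ is freely generated by the image $g$ of the fundamental class.

Write the unit as $e\,g$, with $e\in\bk$. For $2b<b'<\epsilon$, multiplication by the unit is the continuation map, so $e\,(g_b\cdot g_b)=g_{b'}$. Thus $e$ is invertible, and we rescale the fundamental class so that $e=1$. By \eqref{eq:rigid}, the two vectors then agree in $H^0(Z_\epsilon^{hS^1})$, and hence in $H^0((SC^*)^{hS^1})$.
\end{proof}

\section{Viterbo's theorem at the chain level}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
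Restrict $T\to Z$ to $\cO$, and apply Lemma \ref{lem:formal}. We obtain a commutative square of complexes with circle action
\[
\begin{CD}
 \HH_*(A)[-n] @>{\HH_*(\Phi)}>> \HH_*(CW^*)[-n]\\
 @V{\OC}VV @VV{\OC}V\\
 C_*(\LQ;\eta) @>{\cF}>> SC^* .
\end{CD}
\]
The left arrow is an equivalence by Lemma \ref{lem:goodwillie}, and the horizontal arrows are equivalences by Proposition \ref{prop:iso}. So the right arrow is an equivalence too. Use $\Phi$ to identify $CW^*$ with $A$. By Proposition \ref{prop:unit}, the right arrow takes $[Q]$ to $1$. Lemma \ref{lem:formal} and Proposition \ref{prop:limit}(3) now give maps of pointed calculi
\begin{equation}\label{eq:zigzag}
 \big(\HH^*(A),\HH_*(A)[-n],[Q]\big)\xleftarrow{(\CO,\id)}\big(SC^*,\HH_*(A)[-n],[Q]\big)\xrightarrow{(\id,\OC)}\big(SC^*,SC^*,1\big),
\end{equation}
of which the second is an equivalence.

Since $\OC$ is a module map, the composite
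\[
 SC^*\xrightarrow{\ \CO\ }\HH^*(A)\xrightarrow{\ \cap[Q]\ }\HH_*(A)[-n]\xrightarrow{\ \OC\ }SC^*
\]
is multiplication by the unit, that is, the identity. Hence $\cap[Q]$ is surjective on homology. By Lemma \ref{lem:free}, $[Q]$ is then a generator of a free module of rank $1$ over a graded commutative ring. It is therefore a basis, and $\cap[Q]$ is an equivalence. This proves that \eqref{eq:stringcalc} is non-degenerate, and that $\CO$ is an equivalence.

Both maps in \eqref{eq:zigzag} are thus equivalences of non-degenerate pointed calculi. By Theorem \ref{thm:BR}, they come from an equivalence of framed $E_2$-algebras from the string topology algebra to $SC^*$. Its underlying map of complexes is the map of modules in \eqref{eq:zigzag}, which the square identifies with $\cF$.
\end{proof}

\begin{rem}
The proof also shows that $\CO\colon SC^*\to\HH^*(CW^*)$ is an equivalence of $E_2$-algebras. It shows too that the framed $E_2$-algebra $SC^*$ is independent, up to equivalence, of the perturbations chosen in Proposition \ref{prop:count}.
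\end{rem}

\begin{proof}[Proof of Corollary \ref{cor:main}]
We may assume that $g$ preserves base points. By Wu's formula it preserves the Stiefel--Whitney classes, so Remark \ref{rem:xi} shows that the twist of $Q'$ pulls back to that of $Q$. This gives an equivalence of algebras $A\simeq A'$, and hence of their standard calculi.

The proof of Lemma \ref{lem:goodwillie} presents $(\LQ,\eta[n])$ as the factorization homology over $S^1$ of $(\Omega Q,\nu)$, among spaces with a local system of lines. So the induced map $\HH_*(A)\to\HH_*(A')$ is given by $\mathcal Lg$, covered by an equivariant isomorphism of local systems. It takes constant loops to constant loops, and hence a fundamental class to a fundamental class. The pointed calculi \eqref{eq:stringcalc} of $Q$ and $Q'$ are therefore equivalent. Now apply Theorems \ref{thm:BR} and \ref{thm:main}.
\end{proof}

\section{Guide to the literature}\label{sec:lit}

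\subsection{Refinements of Viterbo's theorem}
On homology, the products were compared in \cite{AS2}, the $BV$ structures in \cite{Ab}, the secondary coproducts in \cite{CHO}, and the resulting $BV$ bialgebras in \cite{LO}. The additive isomorphism has been extended to differential graded local coefficients \cite{BDHO}, and lifted to modules over $MU$ and over the sphere spectrum \cite{Bl}; an $S^1$-equivariant spectral version for stably framed $Q$ is in \cite{CK}. For a cotangent fibre, the $A_\infty$ structures were compared in \cite{Ab3}.

The chain-level structures on the two sides are listed as missing in \cite[Sections 2.6 and 3.5]{Ab}, where homotopy invariance of the twisted operations is also predicted. A chain-level comparison is anticipated by Irie \cite{Ir}. The framed $E_2$ statement is asserted in passing in the introduction of \cite{Bl}, with no proof or reference given there. We know of no earlier proof.

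\subsection{Origins of the argument}
Theorem \ref{thm:BR} and the definition of the string topology algebra are due to Brav and Rozenblyum. The use of factorization homology on a half-cylinder is Horel's \cite{Ho}. Lemma \ref{lem:goodwillie} is a twisted form of Goodwillie's theorem \cite{Go}; compare \cite{CCRY}. The bar construction over an operad of Floer data comes from \cite{AGV}. That paper works over the Novikov ring, with completed complexes; we have applied its recipe to linear Hamiltonians, and have not compared the two models. Lemma \ref{lem:compact} adapts the integrated maximum principle of \cite{ASe}.

The moving boundary condition on a half-cylinder, and the idea behind Lemma \ref{lem:stationary} and Proposition \ref{prop:iso}, are those of \cite{AS1}. Thus $\cF$ lifts the Abbondandolo--Schwarz form of Viterbo's isomorphism, of which the map called $\cF$ in \cite{Ab} is a piecewise constant variant. That the open-closed map takes the fundamental class to the unit, on homology and for oriented $Q$, goes back to \cite{Ab2}. The interplay of $\CO$, $\OC$ and the cap product is due to Ganatra \cite{Ga1}, who also made $\OC$ equivariant \cite{Ga2}. The closed-open map was made an $L_\infty$ map in \cite{BES}. What is added here is one operad of labelled surfaces that carries all these maps coherently, the computation of the invariant vector, and the deduction of Theorem \ref{thm:main}.

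\subsection{What is missing: higher genus and spectra}
One would like an equivalence of field theories, for all surfaces with an output on each component. A topological candidate is constructed in \cite{Bi}. Our argument stops at genus $0$ because Theorem \ref{thm:BR} does. To go further, one needs to recognise such a theory from an algebra with a smooth Calabi--Yau structure. The extension theorem of \cite{BSZ} requires a self-dual algebra, which $A$ usually is not. For a lift to ring spectra, Theorem \ref{thm:BR} and Lemma \ref{lem:formal} remain valid, but Section \ref{sec:floer} would need moduli spaces of all dimensions, and the degree argument \eqref{eq:rigid} fails. Finally, we have not compared the algebra of \cite{BR} with other chain-level models of string topology, such as that of \cite{Ir}.

\end{document}
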